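\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dn}{\mathrm d}
\newcommand{\up}{\mathrm u}

\begin{document}

\title[Damping of gravity waves in ideal MHD]{Ideal magnetohydrodynamics with a free surface crossed by the magnetic field: global well-posedness and damping of gravity waves}
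\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three-dimensional, horizontally periodic, infinitely deep ideal conducting liquid under gravity. Its free surface borders a vacuum or a lighter conducting liquid, and is crossed by a uniform magnetic field of any strength and inclination. There is no viscosity, resistivity or surface tension. We prove the following.

(i). Small localized perturbations of the flat equilibrium, rotational or not, generate unique global solutions. This holds for every density ratio.

(ii). The surface returns to the flat state, exponentially fast if the data decay exponentially with depth. In the bulk, the solution converges to Alfv\'en waves moving away from the surface.

Earlier global results for a surface crossed by the field required viscosity or resistivity. Our proof combines the separation of Alfv\'en waves with an explicit formula for the pressure. The formula reduces the motion of the surface to a damped system of three ordinary differential equations for each Fourier mode.
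\end{abstract}

\maketitle

\section{Introduction}
This article studies the long-time motion of a perfectly conducting inviscid liquid whose free surface is threaded by a magnetic field. Let $\T^2=(\R/2\pi\Z)^2$ and $x=(x_h,x_3)\in\T^2\times\R$. The surface is $\Sigma(t)=\{x_3=\eta(t,x_h)\}$, with normal $\mathbf n=(-\na_h\eta,1)$. The density is $\rho=1$ below $\Sigma(t)$ and $\rho=r^2$ above it, where $0\le r\le1$. Wherever $\rho>0$, the velocity $v$, magnetic field $B$ and pressure $p$ obey the ideal MHD equations with gravity $g\ge0$:
\begin{equation}\label{mhd}
\begin{aligned}
&\rho(\p_tv+v\cdot\na v)+\na p=(\na\times B)\times B-\rho ge_3,\\
&\p_tB+v\cdot\na B=B\cdot\na v,\qquad\dv v=\dv B=0.
\end{aligned}
\end{equation}
We assume $B\cdot\mathbf n\ne0$, so the jump conditions force $B$ to be continuous. For $r>0$ we have the \emph{plasma--plasma problem}, in which $\Sigma(t)$ is a contact discontinuity:
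\begin{equation}\label{pp}
\p_t\eta=v\cdot\mathbf n,\qquad v,\ B,\ p\ \text{ are continuous across }\Sigma(t).
\end{equation}
For $r=0$ we have the \emph{plasma--vacuum problem}, with a vacuum field $\hat B$:
\begin{equation}\label{pv}
\begin{aligned}
&\curl\hat B=0,\quad\dv\hat B=0&&\text{above }\Sigma(t),\\
&\p_t\eta=v\cdot\mathbf n,\quad B=\hat B,\quad p=0&&\text{on }\Sigma(t).
\end{aligned}
\end{equation}

We perturb the equilibrium $\eta=0$, $v=0$, $B=\hat B=H$, $p=-\rho gx_3$, where $H=(H_h,1)$ is constant. Every non-horizontal uniform field takes this form after a change of the unit of time and, if necessary, of the sign of $B$. The fields $v$, $b=B-H$ and $\hat b=\hat B-H$ are required to vanish as $|x_3|\to\infty$. Put
\[
\varrho=\sqrt\rho,\qquad g_*=g(1-r^2),\qquad q=p+\rho gx_3+\tfrac12(|B|^2-|H|^2).
\]
In each liquid the Els\"asser variables $z_\pm=\varrho v\pm b$ satisfy
\begin{equation}\label{els}
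\varrho\,\p_tz_\pm+(z_\mp\mp H)\cdot\na z_\pm=-\na q,\qquad\dv z_\pm=0.
\end{equation}
Thus $z_\pm$ travels in the direction $\mp H$. We call $z_+$ in the lower liquid and $z_-$ in the upper liquid \emph{outgoing}, and the other two waves \emph{incoming}.

\subsection{A short review}
In the absence of an interface, Bardos, Sulem and Sulem \cite{BSS} proved that small localized Alfv\'en waves exist globally. The theory was developed further in \cite{HXY,CL1,WZ}. Xu \cite{Xu} obtained estimates in a slab that are uniform in its thickness, by passing the weights $\langle x_1\mp t\rangle$ through an explicit Green function for the pressure. Her method is our starting point.

With $B=0$, the system \eqref{mhd}, \eqref{pv} is the water wave problem. On the whole plane, dispersion gives global solutions for small irrotational data \cite{GMS,Wu}. On a torus this mechanism is absent, and the results we know for general small data give long but finite lifespans \cite{BFP,IP}.

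Most work on ideal MHD with a free boundary assumes that the field is \emph{tangent} to the boundary. See \cite{SWZ,IPTT,HY} for the local theory. In the tangential setting and in two dimensions, global solutions were constructed by Cai and Lei \cite{CL2} for current-vortex sheets, and by Cai \cite{Cai} for the plasma--vacuum problem.

For a \emph{transversal} field, the normal modes are classical \cite[\S96]{Ch}. Wheatley, Pullin and Samtaney \cite{WPS} showed in a linear model that Alfv\'en waves carry vorticity away from the interface and limit its growth. In the nonlinear ideal case, compressible contact discontinuities are known to exist locally in time \cite{MTT,WX2}. The global results concern periodic slabs and use dissipation. Wang \cite{Wang} treated two viscous non-resistive fluids. Wang and Xin \cite{WX1} treated the plasma--vacuum and plasma--plasma problems for inviscid resistive fluids with surface tension.

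To our knowledge, it has remained open whether either problem has global small solutions with no dissipation at all. We show that both do in infinite depth.

\subsection{Difficulties, main observations and strategy}
Three things prevent a direct use of \cite{Xu}. First, the surface couples $z_+$ and $z_-$ linearly, so the pressure is no longer quadratic. Second, periodic gravity waves do not disperse. Third, the moving boundary threatens a loss of derivatives.

We deal with them as follows.
\begin{enumerate}
\item We use Lagrangian coordinates adapted to the field lines, as in \cite{LXZ}. In the wave equation for the volume constraint, the only products of two first-order characteristic derivatives pair an incoming wave with an outgoing one. Such products are integrable along characteristics. As in \cite{WZ}, we measure the separation of the waves by pointwise weights.
\item We split the pressure into a quadratic part, given by a Green function, and a harmonic part. For the Fourier mode $k$, the harmonic part and the surface height solve a system of three ordinary differential equations. Its characteristic polynomial is
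\begin{equation}\label{poly}
\begin{aligned}
P_k(\lambda)={}&(1+r^2)\lambda^3+2(1+r)|k|\lambda^2\\
&+\big(2|k|^2+2(k\cdot H_h)^2+g_*|k|\big)\lambda+2g(1-r)|k|^2.
\end{aligned}
\end{equation}
For $H_h=0$ this is the cubic of \cite{Ch}. When $g_*>0$, its roots lie in a half-plane $\operatorname{Re}\lambda\le-\delta$ independent of $k$. The surface is therefore damped, because it radiates Alfv\'en waves that never return.
\item The linear estimate uses the curl of the forcing, and not its full gradient. The curl of the nonlinear forcing has the form found in Cauchy's invariants, so no derivative is lost. This cancellation is familiar from the Euler equations \cite{EM,FZ}. Here it lets us construct the global solution by a single contraction, with no Rayleigh--Taylor sign condition on the total pressure and no separate local theory.
\end{enumerate}

\subsection{Statement of the results}
A \emph{weight} is a positive, even, integrable function $m$ on $\R$, nonincreasing on $[0,\infty)$, such that $m(0)=1$ and
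\begin{equation}\label{weight}
m(s+h)\le C_me^{\kappa|h|}m(s)\qquad(s,h\in\R).
\end{equation}
The constant $\kappa>0$ is fixed in Theorem \ref{thm1}. Examples are $e^{-\kappa|s|}$ and $(1+|s|)^{-1-\sigma}$ for any $\sigma>0$.

The data $\eta_0,v_0,B_0$, together with $\hat B_0$ if $r=0$, are \emph{admissible} if $\int_{\T^2}\eta_0=0$, $\dv v_0=\dv B_0=0$, and the following holds. For $r>0$, the fields $v_0$ and $B_0$ are continuous across $\Sigma(0)$. For $r=0$, the field $\hat B_0$ is curl free and divergence free, and equals $B_0$ on $\Sigma(0)$. For an integer $N\ge0$ set
\[
\cE_0=\|\eta_0\|_{C^{N+4}}+\sum_{|\alpha|\le N+4}\Big(\sup\frac{|\p^\alpha v_0|+|\p^\alpha b_0|}{m(x_3)}+\sup e^{x_3/2}|\p^\alpha\hat b_0|\Big).
\]
By a \emph{solution} we mean that $\eta$ is $C^1$, that $v,B,\hat B$ are Lipschitz in $(t,x)$ and $q$ is Lipschitz in $x$ on each side, and that the equations hold almost everywhere.

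\subsubsection{Global well-posedness}
\begin{theorem}\label{thm1}
Let $0\le r\le1$, $g\ge0$ and $H_h\in\R^2$. There is $\kappa\in(0,\frac14]$ with the following property. For every weight $m$ and every $N\ge0$ there are $\varepsilon_0,C>0$ such that admissible data with $\cE_0\le\varepsilon_0$ generate a global solution of \eqref{mhd}, \eqref{pp} if $r>0$, and of \eqref{mhd}, \eqref{pv} if $r=0$. For $t\ge0$ it satisfies
\begin{equation}\label{main}
\begin{aligned}
&|z_\pm|+|\na z_\pm|\le C\cE_0\,m(t\pm\varrho x_3),&&|\na q|\le C\cE_0\,m(t),\\
&|\hat b|+|\na\hat b|\le C\cE_0\,m(t)e^{-x_3/2},&&\|\eta(t)\|_{C^{N+1}}\le C\cE_0.
\end{aligned}
\end{equation}
It is unique among solutions for which the Lagrangian norm \eqref{norm} is finite on bounded time intervals.
\end{theorem}

\subsubsection{Asymptotics}
\begin{theorem}\label{thm2}
Let $M(t)=\int_t^\infty m(s)\,ds$. The solution of Theorem \ref{thm1} has the following properties.

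(i) If $g_*>0$, then $\|\eta(t)\|_{C^{N+1}}\le C\cE_0\,m(t)$.

(ii) If $g_*=0$, there is $\eta_\infty$ with $\|\eta(t)-\eta_\infty\|_{L^\infty}\le C\cE_0M(t)$.

(iii) There is a Lipschitz divergence-free field $Z_\dn$ on $\T^2\times\R$ such that
\[
|v-Z_\dn(x+tH)|+|b-Z_\dn(x+tH)|\le C\cE_0M(t)\quad\text{below }\Sigma(t).
\]
If $r>0$, there is another such field $Z_\up$ with
\[
|rv-Z_\up(x-tH/r)|+|b+Z_\up(x-tH/r)|\le C\cE_0M(t)\quad\text{above }\Sigma(t).
\]
\end{theorem}

\begin{remark}
One may take $B_0=\hat B_0=H$, any small $\eta_0$ of mean zero, and any small smooth divergence-free $v_0$ that decays exponentially. For $g_*>0$ the surface then flattens exponentially fast, although the equations are reversible in time. The field may be arbitrarily weak, but $\kappa$ and $\varepsilon_0$ depend on it.
\end{remark}

\begin{remark}
The condition $g_*\ge0$ is sharp already for the linearized problem. If gravity is reversed and $r<1$, then $P_k(0)<0$, so each mode $k\ne0$ has a positive growth rate, whatever the strength of the field. If $g_*=0$, every graph is an equilibrium with $v=0$ and $B=H$, so $\eta_\infty$ need not vanish.
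\end{remark}

\begin{remark}
We impose no higher compatibility conditions on the data. Hence $\na v$ and $\na B$ may jump across the Alfv\'en front issuing from $\Sigma(0)$, and we claim only Lipschitz regularity in the bulk. The uniqueness class contains all sufficiently smooth solutions whose derivatives decay in $x_3$ like the data. Infinite depth is essential to the proof.
\end{remark}

\noindent{\bf Notations.} Constants may depend on $r,g,H_h,m,N$, but never on $t$ or on the frequency. We write $f=\sum_{k\in\Z^2}f_ke^{ik\cdot y_h}$ and $\ell=|k|$, and $\langle f\rangle$ is the horizontal mean. On a single mode, $\na$ means $(ik,\p_3)$. The dot product is bilinear, repeated indices are summed, and suprema are essential. Derivatives are taken on each side of the interface separately. Terms involving the vacuum are omitted when $r>0$.

\section{The Lagrangian geometry, the pressure and technical lemmas}

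\subsection{Lagrangian formulation}
Let $\Sigma=\{y_3=0\}$. The reference domain of the liquid is $\{y_3<0\}$ if $r=0$, and $\{y_3\ne0\}$ if $r>0$. Put
\[
\p_H=H\cdot\na,\qquad D_\pm=\varrho\p_t\pm\p_H,\qquad\Box=D_+D_-,\qquad u_\pm=t\pm\varrho y_3.
\]
Note that $D_\mp u_\pm=0$.

Let $\Psi(s,y_h)$ solve $\p_s\Psi=B_0(\Psi)$ with $\Psi(0,y_h)=(y_h,\eta_0(y_h))$. Define
\[
X_0(y)=\Psi(y_3,y_h-y_3H_h),\quad Y_0=X_0-y,\quad Y_1=v_0\circ X_0,\quad J_0=\det\na X_0.
\]
For small $\cE_0$, the function $\Psi^3-\eta_0(\Psi_h)$ increases in $s$ at rate at least $\frac12$. Since $m$ is integrable, $|\Psi^3-s|\le C\cE_0$, and so $m(\Psi^3)\le Cm(s)$. Differentiating the equation for $\Psi$ and using Gronwall's inequality, we find for $|\alpha|\le N+4$
\begin{equation}\label{data}
|\p^\alpha Y_0|\le C\cE_0,\qquad|\p^\alpha\p_HY_0|+|\p^\alpha Y_1|\le C\cE_0\,m(y_3).
\end{equation}
We have $\p_HX_0=B_0\circ X_0$. By Jacobi's formula, $\dv B_0=\dv v_0=0$ become
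\begin{equation}\label{jac}
\p_HJ_0=0,\qquad\tfrac{d}{ds}\det(\na X_0+s\na Y_1)\big|_{s=0}=0.
\end{equation}

Let $X=y+Y$ be the flow of $v$ starting from $X_0$. The induction equation says that $B\circ X=\p_HX$, so $z_\pm\circ X=D_\pm Y$. We use the identity
\begin{gather*}
\det(I+\na Y)=1+\dv Y+\dv R(Y),\\
R(Y)=\tfrac12(Y\dv Y-Y\cdot\na Y)+Y^1\,\na Y^2\times\na Y^3.
\end{gather*}
Here $\dv R(Y)$ is a polynomial in $\na Y$, with terms of degree two and three. Multiply the momentum equation by $(\na X)^T$ and write $q$ for $q\circ X$. Together with $\det\na X=J_0$, this gives
\begin{equation}\label{lag}
\begin{aligned}
\Box Y+\na q&=F(Y):=-(\Box Y^i)\na Y^i,\\
\dv Y&=G(Y):=J_0-1-\dv R(Y).
\end{aligned}
\end{equation}
The function $c_0=\langle Y_0^3+R^3(Y_0)\rangle$ is bounded. Its derivative $\langle J_0\rangle-1$ is independent of $y_3$ by \eqref{jac}, so $c_0$ is constant. Since $\p_tY$ vanishes at infinity, the mean of the constraint integrates to
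\begin{equation}\label{mean}
\langle Y^3\rangle=\Gamma(Y):=c_0-\langle R^3(Y)\rangle.
\end{equation}

The condition on the pressure reads
\begin{equation}\label{jump}
q_\dn-q_\up=g_*Y^3\quad\text{on }\Sigma,
\end{equation}
where $q_\dn$ is the trace from below. If $r>0$, then $q_\up$ is the trace from above, and $Y,\na Y$ are continuous across $\Sigma$. If $r=0$, then
\[
q_\up:=H\cdot\p_HY+\chi(Y),\qquad\chi(Y)=\tfrac12|\p_HY|^2\big|_\Sigma.
\]

In the vacuum we use $\hat Y(t,y)=Y(t,y_h,0)$, $\hat X=y+\hat Y$ and $\beta=\hat b\circ\hat X$. The remaining conditions in \eqref{pv} are $\p_HY=\beta$ on $\Sigma$ and
\begin{equation}\label{vac}
\begin{aligned}
\curl(\beta-\hat F)&=0,&\hat F&=-\beta^i\na\hat Y^i,\\
\dv(\beta-\hat G)&=0,&\hat G&=(I-\adj\na\hat X)\beta,
\end{aligned}
\end{equation}
for $y_3>0$. We write $\beta_0$ for the initial value of $\beta$.

\subsection{Weighted norms and separation}
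For a function $f(t,y_3)$, extended by zero outside its domain, define
\begin{gather*}
|f|_\infty=\sup|f|,\qquad|f|_\pm=\sup\frac{|f|}{m(u_\pm)},\qquad|f|_m=\sup\frac{|f|}{m(t)},\\
|f|_\cL=\max_{j=-1,0,1}\ \sup_{u\in\R}\frac1{m(u)}\int|f(u+j\varrho y_3,y_3)|\,dy_3,\qquad
|f|_\cV=\sup_{y_3>0,\ t>0}\frac{e^{y_3/2}|f|}{m(t)}.
\end{gather*}
The norm $\cL$ controls integrals along both families of characteristics and along time slices. For the $k$-th mode of a function, set
\begin{gather*}
|f|_\cA=|f|_\infty+|D_+f|_++|D_-f|_-+|\Box f|_\cL,\qquad|f|_\cY=|f|_\cA+|\na f|_\cA,\\
|f|_{m,1}=(1+\ell)|f|_m+|\p_tf|_m,\qquad|f|_{\cV,1}=|f|_\cV+|\na f|_\cV+|\p_tf|_\cV.
\end{gather*}
For each of these norms, $\|f\|_X=\sum_k(1+|k|)^N|f_k|_X$. The norm of the unknown $W=(Y,\beta)$ is
\begin{equation}\label{norm}
\|W\|=\|Y\|_\cY+\|\beta\|_{\cV,1}.
\end{equation}
These norms can be restricted to $0<t<T$. All estimates below then hold with the same proofs and constants.

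\begin{lemma}\label{sep}
Let $\kappa\le\frac14$.

(i) $|f_1f_2|_\cL\le C|f_1|_+|f_2|_-$, and $\|f_1f_2\|_\cA\le C\|f_1\|_\cA\|f_2\|_\cA$.

(ii) Let $\ell\ge1$, and let $\mathcal I$ be one of the two half-lines. For $X=\cL$ or $\cV$,
\[
\big|\ell e^{-\ell|y_3|}c(t)\big|_\cL\le C|c|_m,\qquad
\Big|\mathbf 1_{\mathcal I}\int_{\mathcal I}\ell e^{-\ell|y_3-y'|}|f(t,y')|\,dy'\Big|_X\le C|f|_X.
\]

(iii) If $|f|_\cL<\infty$, then $|f|_m\le|\p_3f|_\cL$. Moreover $\big|\p_t(f|_\Sigma)\big|_m\le C|f|_\cA$.
\end{lemma}

\begin{proof}
(i) On a characteristic, one factor of $m(u_+)m(u_-)$ equals $m(u)$ and the other is integrable. On a time slice, one of $|u_\pm|$ is at least $t$, and again the other factor is integrable. This proves the first bound. The second follows from
\[
\Box(f_1f_2)=f_1\Box f_2+f_2\Box f_1+D_+f_1D_-f_2+D_-f_1D_+f_2
\]
and from Young's inequality in $k$.

(ii) A translation by $h$ in $y_3$ changes the label $u$ of a line by at most $|h|$. By \eqref{weight}, it costs at most $Ce^{|h|/2}$ in either norm, and $\int\ell e^{-\ell|h|}e^{|h|/2}dh\le4$. The first bound follows from \eqref{weight} in the same way.

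(iii) For the first bound, integrate $\p_3f$ from infinity. For the second, use $2\varrho\p_t=D_++D_-$ and let $y_3\to0$.
\end{proof}

In particular, if $\|Y\|_\cY<\infty$, then $\|\Box Y\|_m\le C\|Y\|_\cY$. So $Y$ is $C^1$ on each side, and $\p_tY$, $\p_HY$ are Lipschitz.

\subsection{The Green function for the pressure}
Let $k\ne0$, and put
\[
\zeta_\pm=(ik/\ell,\pm1),\qquad\nu=\ell+ik\cdot H_h.
\]
Then $\na e^{\pm\ell y_3}=\ell\zeta_\pm e^{\pm\ell y_3}$, $\p_He^{\ell y_3}=\nu e^{\ell y_3}$ and $\p_He^{-\ell y_3}=-\bar\nu e^{-\ell y_3}$. For a vector $V$ write
\[
V^\parallel=ik\cdot V_h/\ell,\qquad V^\perp=(k_1V^2-k_2V^1)/\ell,\qquad\omega(V)=\p_3V^\parallel+\ell V^3.
\]
Up to factors of modulus one, $\ell V^\perp$, $\p_3V^\perp$ and $\omega(V)$ are the components of $\curl V$ in an orthonormal frame. Since $\dv V=\ell V^\parallel+\p_3V^3$, we have
\begin{equation}\label{dc}
(\p_3\pm\ell)(\zeta_\pm\cdot V)=\omega(V)\pm\dv V.
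\end{equation}
Given a vector $F$ and a scalar $h$ on a half-line $\mathcal I$, define $V=\mathcal T(F,h)$ by
\begin{equation}\label{green}
V^\perp=F^\perp,\qquad\zeta_\pm\cdot V=\pm\int_{\{y'\in\mathcal I:\ \pm(y_3-y')>0\}}e^{-\ell|y_3-y'|}\big(\omega(F)\pm h\big)\,dy'.
\end{equation}

\begin{lemma}\label{press}
Let $X=\cL$ or $\cV$.

(i) We have $\dv V=h$ and $V+\na q=F$, where $q=-(F-V)^\parallel/\ell$. Moreover
\[
|V|_X+|\na V|_X\le C(|\curl F|_X+|h|_X).
\]

(ii) If $\mathcal I=(0,\infty)$ and $h=\dv\hat G$, then $|V|_\cV\le C(|F|_\cV+|\hat G|_\cV)$.

(iii) A curl-free and divergence-free mode with finite $X$ norm has the form $c(t)\zeta_+e^{\ell y_3}$ on $y_3<0$, and $c(t)\zeta_-e^{-\ell y_3}$ on $y_3>0$.
\end{lemma}

\begin{proof}
By \eqref{dc} and \eqref{green}, $\dv V=h$ and $\omega(V)=\om(F)$. Together with $V^\perp=F^\perp$, the latter identity gives $F-V=\na q$. Lemma \ref{sep}(ii) bounds $\ell\,\zeta_\pm\cdot V$, and then \eqref{dc} bounds $\p_3(\zeta_\pm\cdot V)$. The terms $\ell V^\perp$ and $\p_3V^\perp$ are controlled by $\curl F$. This proves (i).

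For (ii), insert $\omega(F)\pm h=\p_3(F^\parallel\pm\hat G^3)+\ell(F^3\pm\hat G^\parallel)$ in \eqref{green} and integrate by parts. The term at $y'=0$ carries the factor $e^{-\ell y_3}$, and Lemma \ref{sep}(ii) handles the integrals. Part (iii) follows by solving \eqref{dc} with zero right side.
\end{proof}

\subsection{Estimates along characteristics}
For one mode of the data, put
\[
[Y_0,Y_1]=\sum_{j=0,1}\sup\Big(|\na^jY_0|+\frac{|\na^j\p_HY_0|+|\na^jY_1|}{m(y_3)}\Big).
\]

\begin{lemma}\label{wave}
For a fixed $k\in\Z^2$, consider $\Box Y=U$ with $(Y,\p_tY)|_{t=0}=(Y_0,Y_1)$.
\begin{itemize}
\item If $r>0$, assume that $Y_0,\p_HY_0,Y_1$ are continuous across $\Sigma$, and require the same of $Y$ and $\p_HY$.
\item If $r=0$, require $\p_HY|_\Sigma=\phi$, where $\phi(0)=\p_HY_0|_\Sigma$.
\end{itemize}
There is a unique solution, and
\[
|Y|_\cY\le C\big([Y_0,Y_1]+|U|_\cL+|\na U|_\cL+|\phi|_{m,1}\big).
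\]
\end{lemma}

\begin{proof}
Conjugation by $e^{-ik\cdot H_hy_3}$ turns $\p_H$ into $\p_3$ and changes no modulus. So $D_\mp$ differentiates along the lines $u_\pm=\mathrm{const}$. If $D_\mp Z=U$ on a half-line, integration along these lines gives
\begin{equation}\label{trans}
|Z|_\pm\le C\Big(\sup\frac{|Z(0,y_3)|}{m(y_3)}+\big|Z|_\Sigma\big|_m+|U|_\cL\Big).
\end{equation}
The boundary term is needed only for an outgoing wave.

We construct $Z_\pm=D_\pm Y$ from $D_\mp Z_\pm=U$ and $Z_\pm(0)=\varrho Y_1\pm\p_HY_0$. The incoming waves need no boundary data, and \eqref{trans} applies to $Z_\pm$, $\ell Z_\pm$ and $\p_HZ_\pm$. We also have
\begin{equation}\label{dt}
\varrho\p_tZ_\pm=U\pm\p_HZ_\pm,\qquad|U|_m\le|\p_3U|_\cL.
\end{equation}
Hence the traces of the incoming waves are controlled in $|\cdot|_{m,1}$.

On $\Sigma$ we now know $\p_tY-\p_HY$ from below. We know $r\p_tY+\p_HY$ from above, or from $\phi$ if $r=0$. These two quantities determine $\p_tY$ and $\p_HY$ on $\Sigma$, and therefore the boundary values of the outgoing waves, with the same control. At $t=0$ these values agree with the initial data. So the outgoing waves do not jump across the characteristic from the corner.

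We can thus apply \eqref{trans} to each outgoing wave and to its derivatives, taking the boundary value of $\p_HZ_\pm$ from \eqref{dt}. Finally set $Y=Y_0+(2\varrho)^{-1}\int_0^t(Z_++Z_-)$. Since $D_-Z_+=D_+Z_-$, we have $D_\pm Y=Z_\pm$. The bounds for $|Y|_\infty$ and $|\na Y|_\infty$ follow from the integrability of $m$. Each step was forced, which gives uniqueness.
\end{proof}

\subsection{The damped system on the surface}
The next lemma fixes $\kappa$. For $k\ne0$ consider
\begin{equation}\label{ode}
\begin{aligned}
\dot a-r\dot w+\bar\nu a-\nu w&=h_1,\\
r\dot a+\dot w+\bar\nu a+\nu w&=g_*\ell\theta+h_2,\\
\dot\theta+\frac{a+w}{1+r}&=\frac{h_3}\ell,\qquad\quad a(0)=w(0)=0.
\end{aligned}
\end{equation}

\begin{lemma}\label{damp}
There is $\kappa\in(0,\frac14]$, depending only on $r,g,H_h$, such that for every weight $m$ and every $k\ne0$,
\[
|a|_{m,1}+|w|_{m,1}+g_*\ell|\theta|_m\le C\big(\ell|\theta(0)|+|h_1|_m+|h_2|_m+|h_3|_m\big).
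\]
\end{lemma}

\begin{proof}
The vector $\xi=\ell(a,w,\theta)$ solves
\[
\dot\xi=\mathsf M\xi+\ell f+h_3e_3,\qquad\mathsf M=\ell\mathsf M_0+\mathsf M_1,
\]
where $f\in\mathbb C^2\times\{0\}$ and $|f|\le|h_1|+|h_2|$. The matrix $\mathsf M_1$ is constant and comes from the third equation. The matrix $\mathsf M_0$ has zero third row. It depends on $k$ only through $\mu=k\cdot H_h/\ell\in[-|H_h|,|H_h|]$, and does so continuously. The eigenvalues of its upper left $2\times2$ block are the roots of
\[
(1+r^2)\lambda^2+2(1+r)\lambda+2(1+\mu^2).
\]
They have negative real part, uniformly in $\mu$. If $g_*=0$, this block decouples, and its propagator is $O(e^{-\delta\ell t})$ for some $\delta>0$.

Let $g_*>0$. We claim that, for some $\delta>0$ independent of $k$,
\begin{equation}\label{semi}
|e^{t\mathsf M}|\le Ce^{-\delta t},\qquad|e^{t\mathsf M}f|\le C\big(e^{-\delta\ell t}+\ell^{-1}e^{-\delta t}\big)|f|
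\end{equation}
for all $f\in\mathbb C^2\times\{0\}$. The eigenvalues of $\mathsf M$ are the zeros of
\[
\det\begin{pmatrix}\lambda+\bar\nu&-r\lambda-\nu&0\\ r\lambda+\bar\nu&\lambda+\nu&-g_*\ell\\ \frac1{1+r}&\frac1{1+r}&\lambda\end{pmatrix}=P_k(\lambda).
\]
The coefficients of $P_k$ are positive, and
\[
2(1+r)\ell\,(2|\nu|^2+g_*\ell)>(1+r^2)\,\frac{2g_*\ell^2}{1+r}.
\]
By the Routh--Hurwitz criterion, all roots have negative real part. This proves \eqref{semi} for any finite set of frequencies.

For large $\ell$, we have $\mathsf M/\ell=\mathsf M_0+O(\ell^{-1})$. Zero is a simple eigenvalue of $\mathsf M_0$. Its spectral projection $\Pi_0$ vanishes on the range of $\mathsf M_0$, which is $\mathbb C^2\times\{0\}$. Hence $\mathsf M$ has one eigenvalue $\lambda_0=O(1)$, with spectral projection $\Pi=\Pi_0+O(\ell^{-1})$. Cauchy's formula for $\mathsf M/\ell$, on a fixed contour in the left half-plane, gives
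\[
e^{t\mathsf M}=e^{\lambda_0t}\Pi+O(e^{-\delta\ell t}).
\]
Dividing $P_k(\lambda_0)=0$ by $\ell^2$ shows that $\lambda_0=-g(1-r)/(1+\mu^2)+O(\ell^{-1})$. After decreasing $\delta$, we obtain \eqref{semi} for all $k$.

Take $\kappa=\min(\frac14,\frac\delta2)$. By \eqref{weight}, $e^{-\delta t}\le Cm(t)$ and
\[
\int_0^t\big(\ell e^{-\delta\ell(t-s)}+e^{-\delta(t-s)}\big)m(s)\,ds\le Cm(t).
\]
Duhamel's formula now bounds $\ell a$, $\ell w$ and $g_*\ell\theta$. The first two equations of \eqref{ode} then bound $\dot a$ and $\dot w$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Estimates for the linearized system}
Given $F,G$ and $\Gamma(t,y_3)$, consider
\begin{equation}\label{lin}
\begin{gathered}
\Box Y+\na q=F,\qquad\dv Y=G,\qquad\langle Y^3\rangle=\Gamma,\\
q_\dn-q_\up=g_*Y^3\ \text{ on }\Sigma,\qquad(Y,\p_tY)|_{t=0}=(Y_0,Y_1).
\end{gathered}
\end{equation}
If $r>0$, we require $Y$ and $\na Y$ to be continuous across $\Sigma$. If $r=0$, we are also given $\phi$ and $\chi$ on $\Sigma$. We then set $q_\up=H\cdot\p_HY+\chi$ and require
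\begin{equation}\label{linbc}
\p_HY_k=\phi_k+A_k\zeta_-\quad(k\ne0),\qquad\langle\p_HY_h\rangle=\langle\phi_h\rangle\qquad\text{on }\Sigma,
\end{equation}
where the scalars $A_k(t)$ are unknown.

We call the data \emph{compatible} if the following hold.
\begin{itemize}
\item $\p_3\Gamma=\langle G\rangle$.
\item At $t=0$, $(G,\p_tG)=(\dv Y_0,\dv Y_1)$ and $(\Gamma,\p_t\Gamma)=(\langle Y_0^3\rangle,\langle Y_1^3\rangle)$.
\item If $r>0$, then $Y_0,\na Y_0,Y_1,G,\Gamma$ are continuous across $\Sigma$.
\item If $r=0$, then $Y_0$ satisfies \eqref{linbc} at $t=0$ for some numbers $A_k(0)$.
\end{itemize}
The trace of $\p_tG$ at $t=0$ makes sense when $\|G\|_\cA<\infty$, because $D_\pm G$ solve transport equations with integrable sources.

\begin{proposition}\label{linprop}
For compatible data, the linear problem has a unique solution with $\|Y\|_\cY<\infty$, and
\begin{align*}
&\|Y\|_\cY+\|A\|_{m,1}+g_*\big\|\na_hY^3|_\Sigma\big\|_m\\
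&\quad\le C\Big(\sum_k(1+|k|)^N[(Y_0)_k,(Y_1)_k]+\|F\|_\cL+\|\curl F\|_\cL+\|F\|_m\\
&\qquad\qquad+\|G\|_\cA+|\Gamma|_\cA+\|\phi\|_{m,1}+\|\na_h\chi\|_m\Big).
\end{align*}
If $r>0$, the pressure is unique up to a function of $t$.
\end{proposition}

\begin{proof}
We work with one mode and drop the index $k$. Let $\mathcal D$ be the contribution of this mode to the right side, without the factor $(1+|k|)^N$.

{\bf Step 1. The mode $k=0$.} Here $Y^3=\Gamma$ and $\p_3Y^3=G$. The horizontal part solves $\Box Y_h=F_h$, and $|\p_3F_h|\le|\curl F|$, so Lemma \ref{wave} applies. The pressure is obtained by integrating $\p_3q=F^3-\Box\Gamma$ from $\Sigma$.

{\bf Step 2. A first approximation for $k\ne0$.} On each half-line occupied by liquid, let $U^*=\mathcal T(F,\Box G)$. By Lemma \ref{press}(i) and Lemma \ref{sep}(iii),
\[
U^*+\na q^*=F,\qquad\dv U^*=\Box G,\qquad|U^*|_\cL+|\na U^*|_\cL+\ell|q^*|_m\le C\mathcal D.
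\]
The function $q^*$ is absolutely continuous in $y_3$, so its traces obey the same bound.

Let $Y^*$ be given by Lemma \ref{wave}, with source $U^*$ and data $(Y_0,Y_1)$. If $r=0$, we take the boundary datum $\phi+A(0)e^{-\ell t}\zeta_-$ and put $q_\up^*=H\cdot\p_HY^*+\chi$. Since $\ell|A(0)|\le C\mathcal D$, we have $|Y^*|_\cY\le C\mathcal D$ in both cases. By Lemma \ref{sep}(iii), the boundary functions
\[
h_1=(1+r)\p_t(\dv Y^*-G),\qquad h_2=\ell(q_\up^*-q_\dn^*),\qquad h_3=\ell\,\p_tY^{*3}
\]
satisfy $|h_j|_m\le C\mathcal D$. For $r>0$, $h_1$ is the same from both sides, because $\na Y^*$ and $G$ are continuous.

{\bf Step 3. The harmonic correction.} Let $a(t),w(t)$ be Lipschitz functions with $a(0)=w(0)=0$. Put
\begin{align*}
q'&=\ell^{-1}(\dot w+\nu w)e^{\ell y_3}&&\text{for }y_3<0,\\
q'&=-\ell^{-1}(r\dot a+\bar\nu a)e^{-\ell y_3}&&\text{for }y_3>0\text{, if }r>0.
\end{align*}
Let $Y'$ be given by Lemma \ref{wave}, with source $-\na q'$ and zero initial data. If $r=0$, we take the boundary datum $a\zeta_-$ and put $q_\up'=H\cdot\p_HY'=-\ell^{-1}\bar\nu a$. In both cases,
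\begin{equation}\label{qjump}
\ell(q_\dn'-q_\up')=r\dot a+\dot w+\bar\nu a+\nu w.
\end{equation}

The incoming waves of $Y'$ are explicit:
\[
D_-Y'=-w\zeta_+e^{\ell y_3}\quad(y_3<0),\qquad D_+Y'=a\zeta_-e^{-\ell y_3}\quad(y_3>0,\ r>0).
\]
Indeed, the right sides solve the same transport equations and vanish at $t=0$. So, for every $r\ge0$, we have on $\Sigma$
\begin{equation}\label{traces}
\p_tY'=\frac{a\zeta_--w\zeta_+}{1+r},\qquad\p_HY'=\frac{a\zeta_-+rw\zeta_+}{1+r}.
\end{equation}
Now $\dv Y'=\p_HY'^3+(ik,-ik\cdot H_h)\cdot Y'$. The product of $(ik,-ik\cdot H_h)$ with $\zeta_+$ is $-\nu$, and with $\zeta_-$ it is $-\bar\nu$. Therefore
\begin{equation}\label{divtrace}
(1+r)\,\p_t\dv Y'=-\dot a+r\dot w-\bar\nu a+\nu w\quad\text{on }\Sigma.
\end{equation}

Set $Y=Y^*+Y'$, $q=q^*+q'$ and $\theta=Y^3|_\Sigma$. If $r=0$, set also $A=A(0)e^{-\ell t}+a$. The three equations of \eqref{ode} then have the following meaning.
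\begin{itemize}
\item By \eqref{divtrace}, the first says that $\p_t(\dv Y-G)=0$ on $\Sigma$.
\item By \eqref{qjump}, the second says that $q_\dn-q_\up=g_*Y^3$.
\item The third is the third component of the first identity in \eqref{traces}.
\end{itemize}
We therefore choose $a,w$ by solving \eqref{ode} with $\theta(0)=Y_0^3|_\Sigma$. The third equation ensures that its solution $\theta$ is indeed $Y^3|_\Sigma$. Lemma \ref{damp} gives
\[
|a|_{m,1}+|w|_{m,1}+g_*\ell|\theta|_m\le C\mathcal D.
\]
By Lemma \ref{sep}(ii), $|\na q'|_\cL+|\na^2q'|_\cL\le C\mathcal D$. Hence $|Y'|_\cY\le C\mathcal D$ by Lemma \ref{wave}.

{\bf Step 4. The constraint and uniqueness.} Since $q'$ is harmonic, $d=\dv Y-G$ satisfies $\Box d=0$ on each side. Its Cauchy data vanish by compatibility, and its trace on $\Sigma$ vanishes by Step 3. Hence $d=0$. Summation over $k$ gives existence and the estimate.

If all data vanish, then $\Box Y$ is curl free and divergence free. By Lemma \ref{press}(iii) and the uniqueness in Lemma \ref{wave}, $Y$ has the form $Y'$ of Step 3. Then $(a,w,\theta)$ solves the homogeneous system \eqref{ode} with zero data, so $Y=0$.
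\end{proof}

\subsection{The nonlinear terms}
Let $W=(Y,\beta)$. If $r=0$, define the field $V=V(W)$ in the vacuum by
\[
V_k=\mathcal T(\hat F_k,\dv\hat G_k)\quad(k\ne0),\qquad\langle V\rangle=(\langle\hat F_h\rangle,\langle\hat G^3\rangle),
\]
and put $\phi(W)=V|_\Sigma$. By Lemma \ref{press}, a decaying field $\beta$ satisfies \eqref{vac} if and only if, for some scalars $A_k$,
\begin{equation}\label{beta}
\beta=V+\sum_{k\ne0}A_k\zeta_-e^{ik\cdot y_h-|k|y_3}.
\end{equation}

\begin{lemma}\label{nonlin}
The maps
\[
F(Y),\quad G(Y)-(J_0-1),\quad\Gamma(Y)-c_0,\quad\chi(Y),\quad\phi(W),\quad V(W)
\]
are continuous polynomials in $W$, with terms of degree two and three only. The first five are measured in the norms of Proposition \ref{linprop}, and the last in $\|\cdot\|_{\cV,1}$.
\end{lemma}

\begin{proof}
Write $U=\Box Y$. The norms $\|U\|_\cL$, $\|\na U\|_\cL$, $\|U\|_m$ and $\|\na Y\|_\infty$ are bounded by $C\|Y\|_\cY$. The claim for $F$ follows from
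\[
F=-U^i\na Y^i,\qquad\curl F=-\na U^i\times\na Y^i.
\]
Both $R(Y)$ and $\dv R(Y)$ are polynomials in $Y$ and $\na Y$. So Lemma \ref{sep}(i) gives the claim for $G$ and $\Gamma$. For $\chi$, use $\na_h\chi=\p_HY\cdot\na_h\p_HY$ and $2\p_H=D_+-D_-$.

In the vacuum, Lemma \ref{sep}(iii) gives $\|\na\hat Y\|_\infty+\|\p_t\na\hat Y\|_\infty\le C\|Y\|_\cY$. This controls $\hat F$, $\hat G$ and their time derivatives in $\|\cdot\|_\cV$. By Piola's identity,
\[
\curl\hat F=-\na\beta^i\times\na\hat Y^i,\qquad\dv\hat G=(I-\adj\na\hat X)_{ji}\,\p_j\beta^i.
\]
Neither expression contains $\na^2\hat Y$, so both are controlled in $\|\cdot\|_\cV$. For $k\ne0$, Lemma \ref{press}(i) bounds $V$ and $\na V$. Lemma \ref{press}(ii), applied to difference quotients in time, bounds $\p_tV$. For $k=0$ these bounds are immediate from the definition. Finally $\|\phi\|_{m,1}\le C\|V\|_{\cV,1}$.
\end{proof}

\subsection{Completion of the proof}

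{\bf Step 1. The fixed point.} Since $\sum_{k\in\Z^2}(1+|k|)^{-3}<\infty$, the bounds \eqref{data} imply
\[
\sum_k(1+|k|)^N[(Y_0)_k,(Y_1)_k]+\|J_0-1\|_\cA+|c_0|+\|e^{-t}\beta_0\|_{\cV,1}\le C\cE_0.
\]
Here we used $D_\pm J_0=0$.

Let $\mathcal S$ be the set of real $W=(Y,\beta)$ with finite norm and
\[
(Y,\p_tY,\beta)|_{t=0}=(Y_0,Y_1,\beta_0).
\]
If $r>0$, we also require $Y$ and $\na Y$ to be continuous across $\Sigma$. This is a complete metric space. It contains an element of norm at most $C\cE_0$: take $\beta=e^{-t}\beta_0$, and apply Lemma \ref{wave} with $U=0$ and $\phi=\beta|_\Sigma$.

For $W\in\mathcal S$, the data $F(Y),G(Y),\Gamma(Y),\phi(W),\chi(Y)$ are compatible. Indeed,
\[
G(Y)=J_0+\dv Y-\det(I+\na Y),
\]
so \eqref{jac} gives the conditions on $G$ at $t=0$. The identities $\p_3\Gamma=\langle G\rangle$ and $\Gamma(0)=\langle Y_0^3\rangle$ follow from the definition of $c_0$. The difference $\p_t\Gamma(0)-\langle Y_1^3\rangle$ has zero derivative in $y_3$ and vanishes at infinity, so it is zero. If $r>0$, then $G$ and $\Gamma$ inherit continuity from $Y$ and $\na Y$. If $r=0$, then $\beta_0$ satisfies \eqref{vac}, hence \eqref{beta}, and $\p_HY_0=\beta_0$ on $\Sigma$. This gives \eqref{linbc} at $t=0$.

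Solve the linear problem with these data to obtain a new $Y$ and scalars $A_k$. Define a new $\beta$ as the right side of \eqref{beta}, with $V=V(W)$. This defines a map $\Phi:\mathcal S\to\mathcal S$; real values are preserved by uniqueness. For $\|W\|,\|\tilde W\|\le1$, Proposition \ref{linprop} and Lemma \ref{nonlin} give
\begin{align*}
\|\Phi(W)\|&\le C(\cE_0+\|W\|^2),\\
\|\Phi(W)-\Phi(\tilde W)\|&\le C(\|W\|+\|\tilde W\|)\,\|W-\tilde W\|.
\end{align*}
For small $\varepsilon_0$, the map $\Phi$ is thus a contraction on $\{W\in\mathcal S:\|W\|\le C'\cE_0\}$, with a suitable $C'$. Its fixed point satisfies
\begin{equation}\label{final}
\|W\|+g_*\big\|\na_hY^3|_\Sigma\big\|_m\le C\cE_0.
\end{equation}

{\bf Step 2. Return to Eulerian variables.} By \eqref{final}, $Y$ is bounded and $|\na Y|\le\frac12$. So $X(t)$, extended by $\hat X(t)$ if $r=0$, is a bi-Lipschitz map of $\T^2\times\R$ onto itself. It is $C^1$ on each side. It sends $\Sigma$ to the graph of the function $\eta$ defined by
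\begin{equation}\label{eta}
\eta\big(t,y_h+Y_h(t,y_h,0)\big)=Y^3(t,y_h,0).
\end{equation}
Define the Eulerian fields by $v\circ X=\p_tY$, $b\circ X=\p_HY$ and $\hat b\circ\hat X=\beta$. They are Lipschitz.

The first equation of \eqref{lag} is the momentum equation, and $\p_t\p_HX=\p_H\p_tX$ is the induction equation. The second equation of \eqref{lag} says that $\det\na X=J_0$. Since $\p_tJ_0=\p_HJ_0=0$, Jacobi's formula gives $\dv v=\dv B=0$. Differentiating \eqref{eta} gives $\p_t\eta=v\cdot\mathbf n$, and \eqref{jump} is the condition on $p$. For $r>0$, the continuity of $Y$ and $\na Y$ completes \eqref{pp}.

For $r=0$, \eqref{beta} shows that $\hat b$ is curl free and divergence free. By \eqref{linbc}, $b-\hat b=c(t)e_3$ on $\Sigma(t)$ for some function $c(t)$. The fields $b$ and $\hat b$ are divergence free and decay at infinity, so each has zero flux through $\Sigma(t)$. Hence $c=0$, and \eqref{pv} holds.

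Finally, $|x_3-y_3|\le1$, so the weights in $x$ and in $y$ are comparable. The bounds \eqref{main} now follow from \eqref{final}, \eqref{eta} and $\|\na q\|_m\le\|F(Y)\|_m+\|\Box Y\|_m$.

{\bf Step 3. Uniqueness.} Let $\tilde W$ be another solution with the same data and finite norm on $[0,T]$. By \eqref{lag}--\eqref{vac} and the uniqueness in Proposition \ref{linprop}, it is a fixed point of $\Phi$ on that interval. Suppose that $\tilde W=W$ up to a time $T_0\in[0,T)$. We estimate $Z=\tilde W-W$ on $[0,T_0+\tau]$, for small $\tau$.

Expand the polynomials of Lemma \ref{nonlin} around $W$. The terms linear in $Z$ are bounded by $C\cE_0\|Z\|$. We claim that every other term gains a factor $\tau$. Let $f$ denote the displacement part of $Z$ or its gradient, and let $\beta_Z$ be the vacuum part. Integration from $T_0$ gives
\[
\|f\|_\infty\le C\tau\|f\|_\cA,\qquad\|\beta_Z\|_\cV\le C\tau\|\beta_Z\|_{\cV,1}.
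\]
The only products without a factor estimated in one of these two norms are $D_+f_1D_-f_2$, measured in $\cL$. Along characteristics, they are supported on segments of length $O(\tau)$. On a time slice, we bound the incoming factor by $m(t)$. The outgoing factor has $L^1(dy_3)$ norm $O(\tau)$, by integration along characteristics: the source acts for a time at most $\tau$, and the boundary values reach only a strip of width $O(\tau)$. This proves the claim.

It follows that
\[
\|Z\|\le C\cE_0\|Z\|+C\tau\big(\|Z\|^2+\|Z\|^3\big).
\]
The norm of $Z$ on $[0,T]$ is finite. So $Z=0$ on $[0,T_0+\tau]$, for some $\tau>0$ independent of $T_0$. Iterating, we get $\tilde W=W$ on $[0,T]$. Theorem \ref{thm1} is proved. \qed

\section{Proof of Theorem \ref{thm2}}

{\bf Step 1. The surface.} The field $v$ is divergence free and decays as $x_3\to-\infty$. Hence $\frac d{dt}\int\eta=\int v\cdot\mathbf n=0$, and $\eta(t)$ has mean zero.

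Let $g_*>0$. By \eqref{final},
\[
\|\na_hY^3(t,\cdot,0)\|_{C^N}\le C\cE_0\,m(t),\qquad\|Y_h(t,\cdot,0)\|_{C^{N+1}}\le C\cE_0.
\]
Differentiating \eqref{eta}, we obtain $\|\na_h\eta(t)\|_{C^N}\le C\cE_0m(t)$. This proves (i).

For any $g_*\ge0$, \eqref{main} gives $|\p_t\eta|=|v\cdot\mathbf n|\le C\cE_0m(t)$. Integration in time proves (ii).

{\bf Step 2. The outgoing waves.} In the lower liquid, \eqref{main} gives $|z_-|\le C\cE_0m(t)$. By \eqref{els} and \eqref{main},
\[
|(\p_t-H\cdot\na)z_+|\le|z_-||\na z_+|+|\na q|\le C\cE_0\,m(t).
\]
The function $\eta$ and its first derivatives are small. So for every $x\in\T^2\times\R$, the point $x-tH$ lies below $\Sigma(t)$ for large $t$, and once there it stays there. Therefore
\[
Z_\dn(x)=\tfrac12\lim_{t\to\infty}z_+(t,x-tH)
\]
exists, and $|z_+(t,x)-2Z_\dn(x+tH)|\le C\cE_0M(t)$ below $\Sigma(t)$. The convergence is locally uniform and $\na z_+$ is bounded, so $Z_\dn$ is Lipschitz and divergence free.

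Since $v=\frac12(z_++z_-)$, $b=\frac12(z_+-z_-)$ and $m(t)\le CM(t)$, the first estimate in (iii) follows. For $r>0$, the same argument applies to $z_-$ in the upper liquid, along the lines $x+tH/r$. It gives $Z_\up(x)=\frac12\lim_{t\to\infty}z_-(t,x+tH/r)$ and the second estimate. Theorem \ref{thm2} is proved. \qed

\end{document}
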